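\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\K{\mathcal K}
\def\N{\mathcal N}
\def\U{\mathcal U}
\def\rr{\mathsf r}
\def\sv{\mathsf s}
\def\hh{\mathsf h}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Power}{Power}
\DeclareMathOperator{\power}{power}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Roots of Hamiltonian diffeomorphisms and Hofer distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
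We construct Hamiltonian diffeomorphisms that are arbitrarily far, in Hofer's metric, from all $k$-th powers, for all $k\ge2$ at once. We do this on the two-sphere and on $\Sigma_g\times M$, where $g\ge1$ and $M$ is any closed symplectic manifold. For products, this extends a theorem of J.~Zhang from large prime exponents and $g\geq4$ to all exponents and all positive genera. Together with the sphere, it completes the proof of a conjecture of Polterovich and Shelukhin in dimension two. The tools are barcodes with local coefficients and, for the sphere, a winding number on the braid group that refines Floer theory in the fourth symmetric product.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Hamiltonian diffeomorphism generated by a time-independent function has roots of all orders. Polterovich and Shelukhin \cite{PS16} asked how far a general one can be from having a root. We begin with the notation.

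Let $(X,\omega)$ be a closed connected symplectic manifold. A Hamiltonian $H\colon\R/\Z\times X\to\R$ has flow $\phi^t_H$ and length
\[
\|H\|=\int_0^1\bigl(\max H_t-\min H_t\bigr)\,dt .
\]
Hofer's distance $d_H(\phi,\psi)$ is the infimum of the lengths of Hamiltonians generating $\phi^{-1}\psi$. It is a bi-invariant metric on $\Ham(X)$.

\begin{dfn}
For $k\ge2$ let $\Power_k(X)=\{\psi^k\mid\psi\in\Ham(X)\}$, and let $\Power(X)=\bigcup_{k\ge2}\Power_k(X)$. Put
\[
\power_k(X)=\sup_\phi d_H(\phi,\Power_k(X)),\qquad
\power(X)=\sup_\phi d_H(\phi,\Power(X)).
\]
Define $\aut(X)$ in the same way from the set of autonomous Hamiltonian diffeomorphisms.
\end{dfn}

Clearly $\power(X)\le\power_k(X)\le\aut(X)$ for every $k$.

\begin{conj}[\cite{PS16}, see also \cite{PSS17}]\label{conj}
If $\dim X>0$, then $\power_k(X)=+\infty$ for every $k\ge2$.
\end{conj}

Let $\Sigma_g$ be the closed oriented surface of genus $g$ with an area form. The conjecture was proved in \cite{PS16} for $\Sigma_g\times M$ with $g\ge4$ and $M$ symplectically aspherical. For general $M$ the known result is the following.

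\begin{theorem}[Zhang \cite{Zha19}]
If $g\ge4$, $M$ is a closed symplectic manifold and $p>2\sum_ib_i(M)$ is prime, then $\power_p(\Sigma_g\times M)=+\infty$.
\end{theorem}

For monotone $M$, Polterovich, Shelukhin and Stojisavljevi\'c \cite{PSS17} reached every prime that fails to divide the rank, in some degree, of quantum multiplication by some homogeneous class. Chor \cite{Cho} treated surfaces of genus $2$ and $3$. Wang \cite{Wan} treated aspherical manifolds containing a suitable pair of Lagrangian tori.

In genus at most one, the results known to us concern other subsets of $\Ham$. Khanevsky \cite{Kha} proved $\aut(T^2)=+\infty$, and Grunder \cite{Gru} strengthened this to maps of bounded entropy. Polterovich and Shelukhin \cite{PS26} recently proved $\aut(S^2)=+\infty$. Their examples are the iterates of a single map, so they are themselves powers.

Our main result is the following.

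\begin{theorem}\label{main}
Let $X=S^2$, or let $X=\Sigma_g\times M$, where $g\ge1$ and $M$ is any closed connected symplectic manifold, possibly a point. Then
\[
\power(X)=+\infty .
\]
In particular $\power_k(X)=+\infty$ for every $k\ge2$.
\end{theorem}

\begin{cor}
Conjecture \ref{conj} holds for every closed surface. Moreover $\aut(\Sigma_g\times M)=+\infty$ for every $g\ge1$ and every closed $M$.
\end{cor}

\begin{remark}
We do not prove Conjecture \ref{conj} in general, and our method does not reach $S^2\times M$ for arbitrary $M$. The full conjecture would imply that $\Ham(X)$ always has infinite Hofer diameter, which is open \cite[Problem 20]{MS17}. As in \cite{Zha19}, the case of a general $M$ relies on virtual techniques. The case of surfaces does not.
\end{remark}

\subsection{Outline of the paper and summary of results}

The two cases use the same obstruction. Suppose a Floer group has coefficients in a local system whose holonomy along the orbits is an indeterminate $z$. If the diffeomorphism is a $k$-th power, then rotating loops by $1/k$ gives a $k$-th root of $z$ acting on this group, and the group may be too small for that. Loop rotation was first used to obstruct roots in \cite{PS16}. For other uses of local systems that are nontrivial along the circle action, see \cite{AFO}.

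\subsubsection{Products}
Let $X=\Sigma_g\times M$ with $g\geq1$, and let $\alpha\in H_1(\Sigma_g;\Z)$ be primitive. An \emph{$\alpha$-orbit} is a $1$-periodic orbit whose projection to $\Sigma_g$ has class $\alpha$. In Section \ref{prelim} we attach a collection of \emph{bars} to the $\alpha$-orbits. The next two propositions are proved in Sections \ref{sec-div} and \ref{sec-egg}.

\begin{prop}\label{div}
Suppose $\phi\in\Ham(X)$ has exactly $2m$ $\alpha$-orbits, all nondegenerate, and a bar of length greater than $\ell$. Then $d_H(\phi,\Power_N(X))\ge\ell/2$ for every $N>m$.
\end{prop}

\begin{prop}\label{egg}
There are $\alpha$ and $m$ such that, for every $\lambda>0$, some $\phi_\lambda\in\Ham(X)$ has exactly $2m$ $\alpha$-orbits, all nondegenerate, and a bar of length greater than $\lambda$.
\end{prop}

These deal with all large exponents, prime or not. The small exponents then follow from an elementary observation.

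\begin{lemma}\label{amplify}
If $\power(X)<C<+\infty$ and $m\ge1$, then every $\phi\in\Ham(X)$ lies within distance $2Cm$ of $\Power_N(X)$ for some $N>m$.
\end{lemma}

\begin{proof}
Put $\psi_0=\phi$. Choose successively $\psi_i$ and $k_i\ge2$ with $d_H(\psi_{i-1},\psi_i^{k_i})\le C$. Let $N_0=1$ and $N_i=k_1\cdots k_i$. By bi-invariance,
\[
d_H\bigl(\psi_{i-1}^{N_{i-1}},\psi_i^{N_i}\bigr)\le CN_{i-1}.
\]
If $j$ is the first index with $N_j>m$, then
\[
d_H(\phi,\psi_j^{N_j})\le C(N_0+\dots+N_{j-1})\le2CN_{j-1}\le2Cm.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for products]
If $\power(X)<C<+\infty$, then Propositions \ref{div} and \ref{egg} and Lemma \ref{amplify} give $\lambda/2\le2Cm$ for all $\lambda$. This is absurd.
\end{proof}

\subsubsection{The sphere}
Normalize the area of $S^2$ to be $1$. Fix disjoint closed discs $D_1,\dots,D_4$ of area $q=6/25$, and slightly larger open discs $D_i'$ with disjoint closures. Let $W=\Sym^4(S^2)\cong\mathbb{CP}^4$, let $\Delta\subset W$ be the discriminant, and put
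\[
L=\partial D_1\times\dots\times\partial D_4\ \subset\ \U=D_1'\times\dots\times D_4'\ \subset\ W\setminus\Delta .
\]
Since $\U$ is contractible, a path in $W\setminus\Delta$ with endpoints in $\U$ defines an element of the spherical braid group $B_4(S^2)=\pi_1(W\setminus\Delta)$. This group has generators $\sigma_1,\sigma_2,\sigma_3$, subject to the braid relations and $\sigma_1\sigma_2\sigma_3^2\sigma_2\sigma_1=1$. Hence there is a surjection
\[
B_4(S^2)\to\Gamma=\langle\rr,\sv\mid\rr^3=\sv^2=1\rangle,\qquad
\sigma_1,\sigma_3\mapsto\rr\sv,\quad\sigma_2\mapsto\sv\rr .
\]
We call the resulting element of $\Gamma$ the \emph{class} of the path. Let $d$ be the bi-invariant word metric on $\Gamma$ whose generators are all conjugates of $(\rr\sv)^{\pm1}$.

Rotate once a disc that contains $D_1'\cup D_2'$ and avoids $D_3'\cup D_4'$, and cut the rotation off in a collar. This Hamiltonian isotopy traces the braid $\sigma_1^2$, and its time-one map is the identity on every $D_i'$. We realize $\sigma_2^{-2}$ in the same way. By concatenation we obtain $\phi_n\in\Ham(S^2)$, equal to the identity on every $D_i'$, whose braid $\prod_{i=1}^n\sigma_1^{2i+2}\sigma_2^{-2}$ has class
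\[
\beta=\beta_n=\prod_{i=1}^n(\rr\sv)^{2i+2}(\rr^{-1}\sv)^2 .
\]
Every Hamiltonian isotopy ending at $\phi_n$ gives the same class. Indeed, a loop of diffeomorphisms traces a central braid, and $\Gamma$ has trivial centre.

\begin{theorem}\label{sphere}
There are constants $c,C>0$ such that, for all $n$,
\[
d_H(\phi_n,\Power(S^2))\ge cn-C .
\]
\end{theorem}

We take from \cite{PS26} the use of this torus $L$, and the principle that Hofer's metric bounds the number of intersections of Floer solutions with $\Delta$, hence the $d$-distance between braids. To detect roots we need more, namely a substitute for the local system. For $R\ge1$ let
\[
Z_R=\{g\in\Gamma\mid d(g\beta,\beta g)\le R\}.
\]

\begin{prop}\label{winding}
If $n>4(54R+36)$, there is a function $w\colon Z_R\to\Z$ such that
\begin{itemize}
\item[(i)] $w(\beta)=1$;
\item[(ii)] $w(gh)=w(g)+w(h)$ whenever $g,h,gh\in Z_R$;
\item[(iii)] $w(g)=w(h)$ whenever $g,h\in Z_R$ and $d(g,h)\le R$.
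\end{itemize}
\end{prop}

\begin{prop}\label{operators}
There is a universal constant $C_0\geq1$ with the following property. Suppose that $d_H(\phi_n,\Power_k(S^2))<\delta$, and that a function $w$ satisfying (i)--(iii) exists for $R=C_0(\delta+1)$. Then there are square matrices $E_j$, $j\ge0$, over $\F_2[z^{\pm1}]$ such that
\[
E_iE_j=E_{i+j},\qquad E_k=zE_0,\qquad\operatorname{rank}(E_0|_{z=1})=1 .
\]
\end{prop}

These propositions are proved in Sections \ref{sec-wind} and \ref{sec-op}.

\begin{proof}[Proof of Theorem \ref{sphere}]
Matrices as in Proposition \ref{operators} cannot exist for $k\ge2$. The matrix $E_0$ is idempotent, so its image is a free direct summand over $\F_2[z^{\pm1}]$. Setting $z=1$ shows that this summand has rank one. It is preserved by $E_1$, which therefore acts on it by a Laurent polynomial $e$. Then $e^k=z$, which is impossible.

Hence $d_H(\phi_n,\Power(S^2))<\delta$ implies $n\le4(54C_0(\delta+1)+36)$.
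\end{proof}

\section{Preliminaries on Floer theory}\label{prelim}

\subsection{Barcodes with local coefficients}

Let $X=\Sigma_g\times M$ and $\alpha$ be as above. Choose $\xi\in H^1(\Sigma_g;\Z)$ with $\xi(\alpha)=1$. Let $\K=\mathbb Q(z)$, and let $\mathcal L$ be the rank one local system over $\K$ on $X$ with holonomy $z^{\xi(\cdot)}$. Its holonomy along every $\alpha$-orbit is $z$. Let
\[
\Lambda_0=\Bigl\{\sum a_iT^{b_i}\Bigm|a_i\in\K,\ b_i\ge0,\ b_i\to\infty\Bigr\}.
\]
This is a valuation ring. We write $\Lambda_+$ for its maximal ideal.

Suppose the $\alpha$-orbits of $H$ are nondegenerate. The Floer complex $CF(H)$ is the sum of the modules $\mathcal L_{x(0)}\otimes\Lambda_0$ over all $\alpha$-orbits $x$. Its differential counts a Floer cylinder $u$ with the weight $T^{E(u)}$, where $E$ is the energy, times parallel transport along $u(\cdot,0)$. We write $HF(H)$ for its homology and use the following standard properties.

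\begin{itemize}
\item[(F1)] If $\|H-G\|<\delta$, there are chain maps $CF(H)\to CF(G)$ and $CF(G)\to CF(H)$ whose two compositions are homotopic to $T^\delta$.
\item[(F2)] The complexes defined by one Hamiltonian and two choices of auxiliary data are related by a chain isomorphism that is congruent to the identity modulo $\Lambda_+$.
\item[(F3)] Let $\theta\colon\R/\Z\to\Ham(X)$ be a loop, and let $H'$ generate $\theta_t\phi_H^t\theta_0^{-1}$. Choose a Hamiltonian isotopy from the identity to $\theta_0$. Then $x(t)\mapsto\theta_tx(t)$, combined with parallel transport along this isotopy and a sign on each generator, is an isomorphism $CF(H)\to CF(H')$. Here $CF(H')$ is formed with the transported auxiliary data.
\item[(F4)] If $H$ is a Hamiltonian on $\Sigma_g$ and $h$ is a nondegenerate Hamiltonian on $M$, then $CF(H\oplus h)\cong CF(H)\otimes_{\Lambda_0}CF(h)$. Here $CF(h)$ is the usual Floer complex of $M$, whose homology becomes that of $M$ after inverting $T$.
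\end{itemize}

For the construction see \cite{HS} in the semipositive case and \cite{FO,Par,BX} in general. For non-contractible orbits, loops and products see \cite{Ush13}; the same package underlies \cite{Zha19}. In (F3), $\alpha$-orbits go to $\alpha$-orbits because the orbits of a Hamiltonian loop vanish in real homology.

The local system causes no additional difficulty (compare \cite{OP}). Parallel transport along $u(\cdot,0)$ is locally constant on each compactified moduli space, multiplicative under breaking, and unaffected by sphere bubbles. So each identity between counts holds separately for each value of the weight.

A finite free complex over $\Lambda_0$ is a direct sum of copies of $\Lambda_0$ and of complexes $\Lambda_0\xrightarrow{T^\ell}\Lambda_0$; see \cite{UZ}. A $C^2$-small Hamiltonian has no $\alpha$-orbits, so $HF(H)$ is torsion by (F1). Thus
\[
HF(H)\cong\bigoplus_{i=1}^m\Lambda_0/T^{\ell_i},
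\]
where $2m$ is the number of $\alpha$-orbits. The numbers $\ell_i$ are the lengths of the \emph{bars}. By (F2) and (F3), they depend only on $\phi=\phi_H^1$. For $b\geq0$ put $\N_\phi(b)=\#\{i\mid\ell_i>b\}$.

\begin{lemma}\label{stab}
If $d_H(\phi,\phi')<\delta$, then $\N_\phi(b+\delta)\le\N_{\phi'}(b)$.
\end{lemma}

\begin{proof}
Choose generating Hamiltonians with $\|H-G\|<\delta$. The number $\N_\phi(b)$ is the minimal number of generators of $T^bHF(H)$. By (F1), $T^{b+\delta}HF(H)$ is a quotient of a finitely generated submodule of $T^bHF(G)$. Over a valuation ring, passing to such a subquotient does not increase the number of generators.
\end{proof}

\subsection{Floer theory in the symmetric product}\label{sub-sym}

Let $\eta=1/30$, so that $(1-4q)+6\eta=q$. We use the following result from \cite[Lemma 4.21 and Theorem 5.11]{CHMSS}, in the form recalled in \cite[\S3.1]{PS26}.

\emph{Fix a suitable complex structure on $S^2$. For each small neighbourhood $V$ of $\Delta$ there is a K\"ahler form $\omega_V$ on $W$ that agrees outside $V$ with the form induced by the product, and such that}
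\[
\omega_V(u)+\eta\,(u\cdot\Delta)=\tfrac q2\,\mu(u)\qquad\text{for all }u\in\pi_2(W,L).
\]
\emph{Here $\mu$ is the Maslov index. The potential that counts holomorphic discs of Maslov index $2$ on $L$ is $x_1+x_2+x_3+x_4+(x_1x_2x_3x_4)^{-1}$.}

It is convenient to absorb the second term into the symplectic form. Let $\varrho$ be the logarithm of the squared Fubini--Study norm of the discriminant, so that $dd^c\varrho=-\Theta$ off $\Delta$ for a K\"ahler form $\Theta$. Let $\kappa$ be a convex function that is constant near $-\infty$ and satisfies $\kappa(y)=y$ for $y\ge-y_0$. For large $y_0$ the form
\[
\tau=\Theta+dd^c\kappa(\varrho)=(1-\kappa')\Theta+\kappa''d\varrho\wedge d^c\varrho
\]
is smooth, closed, semipositive and supported in $V$. By the Poincar\'e--Lelong formula, $\int u^*\tau=u\cdot\Delta$ whenever the boundary of $u$ lies outside $V$. Hence $\Omega=\omega_V+\eta\tau$ is a K\"ahler form for which $L$ is monotone, with minimal Maslov number $2$.

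We work in $(W,\Omega)$ with coefficients in $\F_2$, and we set the Novikov variable equal to $1$. \emph{All Hamiltonians vanish on $V$, and all almost complex structures are standard on $V$.} This is no obstacle to transversality, because $L$ and all chords that we use lie outside $\overline V$.

We recall the operations of monotone Floer theory; see \cite[\S8]{Sei}, \cite[\S2]{She} and \cite{BC}. Let $S$ be a connected bordered Riemann surface with strip-like ends, at least one on each boundary component. Let $K$ be a Hamiltonian-valued $1$-form on $S$ that vanishes on $L$ in directions tangent to $\partial S$, and has the form $H_t\,dt$ on each end. We consider maps $u\colon(S,\partial S)\to(W,L)$ solving $(du-X_K)^{0,1}=0$.

Counting rigid solutions defines a map between the Floer complexes $CF(L;H)$ attached to the ends. On homology this map depends only on the topological type of $S$. For long gluing necks, rigid solutions on a glued surface correspond bijectively to tuples of rigid solutions on the pieces. Bubbling does not occur in the moduli spaces of dimension at most one that define and compare these maps, because a bubble lowers the index by at least $2$.

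Let $\|K\|$ be the integral over $S$ of the maximum over $W$ of the absolute value of the curvature of $K$. Then $E(u)\le E^{\rm top}(u)+\|K\|$, where $E^{\rm top}$ is the topological energy. A solution is holomorphic on $u^{-1}(V)$. So it meets $\Delta$ in finitely many points with positive multiplicities, and $E(u)\ge\eta\int u^*\tau$. Therefore
\begin{equation}\label{energy}
\eta\,(u\cdot\Delta)\le E^{\rm top}(u)+\|K\| .
\end{equation}

For a chord $x$, let $\widetilde{\mathcal A}(x)$ be its action minus $q/2$ times its index. By monotonicity this does not depend on a capping. Since $W$ is simply connected, monotonicity holds on all of $H_2(W,L)$. So a solution with inputs $x_i$ and output $y$ satisfies
\begin{equation}\label{index}
E^{\rm top}(u)=\tfrac q2\ind(u)+\sum_i\widetilde{\mathcal A}(x_i)-\widetilde{\mathcal A}(y)+c_S ,
\end{equation}
where $c_S$ depends only on the topological type of $S$.

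Finally, let $A\colon HF(L)\to HF(L)$ be the operation defined by an annulus with an input on one boundary circle and an output on the other.

\begin{lemma}\label{annulus}
We have $\dim HF(L)=16$, and the image of $A$ is spanned by the unit.
\end{lemma}

\begin{proof}
The boundaries of the five disc classes in the potential add up to zero. Since $L$ is a torus, it follows that $HF(L)\cong H_*(L;\F_2)$; see \cite[\S6.1]{BC}.

Stretching the annulus gives $A=CO\circ OC$. Here the closed--open map $CO$ is a unital ring homomorphism from $QH(W)=\F_2[\hh]/(\hh^5-1)$ to $HF(L)$. The open--closed map $OC$ is a map of $QH(W)$-modules and is dual to $CO$; see \cite[Theorem A]{BC}.

For degree reasons, $CO(\hh)$ is the classical restriction $\hh|_L$ plus a multiple of the unit. The restriction vanishes, since $L$ is Lagrangian and $H^2(L;\Z)$ has no torsion. As $\hh$ is invertible, we get $CO(\hh)=1$.

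Hence the image of $OC$ is fixed by multiplication by $\hh$. It is nonzero by duality, so it is spanned by $1+\hh+\dots+\hh^4$. The map $CO$ sends this class to $5=1$.
\end{proof}

\section{Proof of Proposition \ref{div}}\label{sec-div}

As in \cite{Zha19}, we only need to know loop rotation to leading order at the chain level. The local system replaces the passage to an iterate and its eigenspaces.

\begin{lemma}\label{Ndiv}
If the $\alpha$-orbits of $\psi^N$ are nondegenerate, then $N$ divides $\N_{\psi^N}(b)$ for every $b\ge0$.
\end{lemma}

\begin{proof}
Let $F$ generate $\psi$ and put $G_t=NF_{Nt}$. Then $\phi^1_G=\psi^N$ and $\phi_G^{t+1/N}=\phi_G^t\psi$. The family $\theta_t=\phi_G^t\psi(\phi_G^t)^{-1}$ is $1$-periodic. It satisfies $\theta_t\phi_G^t\theta_0^{-1}=\phi_G^t$, and it sends an orbit $x(t)$ to $x(t+1/N)$.

Apply (F3) with the isotopy $\phi_F^t$, and then apply (F2). We obtain a chain automorphism $S$ of $CF(G)$. Modulo $\Lambda_+$ and up to signs, $S$ rotates each orbit by $1/N$ and transports its coefficient along the orbit. Thus $S^N$ acts on each generator by $\pm z$ modulo $\Lambda_+$. It follows that
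\[
S^{2N}=z^2+T^\epsilon B
\]
for some $\epsilon>0$ and some $\Lambda_0$-linear map $B$. Since $CF(G)$ is free, $B$ is a chain map.

Therefore $S^{2N}=z^2$ on the $\K$-vector space $T^bHF(G)/\Lambda_+T^bHF(G)$, whose dimension is $\N=\N_{\psi^N}(b)$. On this space $(\det S)^{2N}=z^{2\N}$. Comparing orders of vanishing at $z=0$ shows that $N$ divides $\N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{div}]
Suppose $d_H(\phi,\psi^N)<\ell/2$. After a small perturbation of $\psi$, we may assume that $\psi^N$ is nondegenerate. Lemma \ref{stab} gives
\[
1\le\N_\phi(\ell)\le\N_{\psi^N}(\ell/2)\le\N_\phi(0)\le m .
\]
By Lemma \ref{Ndiv}, $N\le m$.
\end{proof}

\section{Computation of the egg-beater model and its products}\label{sec-egg}

We use an egg-beater map in the sense of \cite{PS16}, built on two curves that meet only once, as in \cite{Kha,Wan}. For small $\epsilon$, a neighbourhood of two such curves in $\Sigma_g$ is symplectomorphic to
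\[
U=\{(x,y)\in\R^2/\Z^2\mid|x|<\epsilon\text{ or }|y|<\epsilon\},\qquad\omega=dx\wedge dy .
\]
The group $H_1(U)=\Z^2$ embeds in $H_1(\Sigma_g)$ as a direct summand. Let $\alpha=(-1,1)$.

Choose a function $f$ supported in $(-\epsilon,\epsilon)$ such that $f'=1$ at exactly two points $p_0<p_1$, with $f''(p_0)>0>f''(p_1)$. Choose a bump function $\chi$ supported in $(p_0,\epsilon)$ that equals $1$ near $p_1$, is nondecreasing to the left of $p_1$, and is nonincreasing to its right. Put $f_\lambda=f+\lambda\chi$. For every $\lambda\ge0$, the only solutions of $f_\lambda'=1$ are $p_0$ and $p_1$.

Let $H_\lambda$ be the concatenation of the Hamiltonians $f_\lambda(x)$ and $f_\lambda(y)$, extended by zero to $\Sigma_g$. On $U$ its time-one map is
\[
(x,y)\mapsto(x-f_\lambda'(y'),\,y'),\qquad y'=y+f_\lambda'(x).
\]
So $H_\lambda$ has exactly four $\alpha$-orbits $x_{ij}$, starting at $(p_i,p_j)$ for $i,j\in\{0,1\}$. These loops do not depend on $\lambda$. The integral of $H_\lambda$ along $x_{ij}$ is $(i+j)\lambda$ plus a constant.

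\begin{lemma}\label{longbar}
The Hamiltonian $H_\lambda$ on $\Sigma_g$ has a bar of length greater than $\lambda$.
\end{lemma}

\begin{proof}
Since $c_1$ vanishes on all tori in $\Sigma_g$, the complex is $\Z$-graded, and the maps in (F1) preserve the degree.

The linearized flow along $x_{ij}$ is a concatenation of two shears, with parameters $a=f''(p_i)$ and $b=f''(p_j)$. Its endpoint $\Phi$ satisfies $\det(1-\Phi)=ab\ne0$. We may therefore scale $a$ and $b$ towards zero without changing the Conley--Zehnder index. Up to a common shift, the degree of $x_{ij}$ is then the Morse index of $ax^2+by^2$, which is $i+j$.

Thus $HF_0(H_\lambda)=\Lambda_0/T^{\ell(\lambda)}$, where $\ell(\lambda)>0$ is the energy of some cylinder from $x_{10}$ or $x_{01}$ to $x_{00}$. This energy is a difference of actions. So $\ell(\lambda)-\lambda$ belongs to a countable set that does not depend on $\lambda$. By (F1), $\ell$ is continuous. Hence $\ell(\lambda)-\lambda$ is constant, and $\ell(\lambda)=\lambda+\ell(0)>\lambda$.
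\end{proof}

\begin{proof}[Proof of Proposition \ref{egg}]
Fix a nondegenerate Hamiltonian $h$ on $M$, with $m_0$ one-periodic orbits. Let $\phi_\lambda$ be the time-one map of $H_\lambda\oplus h$. It has $4m_0$ $\alpha$-orbits, all nondegenerate.

The homology of $CF(h)$ is not torsion, so $CF(h)$ has a direct summand $\Lambda_0$ with zero differential. By (F4), $CF(H_\lambda)$ is a direct summand of $CF(H_\lambda\oplus h)$. Now apply Lemma \ref{longbar} and take $m=2m_0$.
\end{proof}

\section{Proof of Proposition \ref{winding}}\label{sec-wind}

We use a non-abelian version of the syllable-counting quasimorphisms of Rolli \cite{Rol}. Let $F_n$ be the free group on $e_1,\dots,e_n$. For $u,v\in F_n$, write $u\equiv_mv$ if $u$ and $v$ become equal after at most $m$ of the generators are set equal to $1$. Such congruences can be multiplied and chained, and their subscripts then add.

Each $g\in\Gamma$ has a unique reduced word, in which the letters $\sv$ and $\rr^{\pm1}$ alternate. List the exponents of $\rr$ in this word, and cut the list into maximal runs of equal signs. To a run of sign $\pm$ and length $2i+2$, with $1\le i\le n$, assign $e_i^{\pm1}$. To any other run assign $1$. Let $\rho(g)\in F_n$ be the ordered product of these elements. Then
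\[
\rho(g^{-1})=\rho(g)^{-1},\qquad\rho(\rr^{\pm1})=\rho(\rr\sv)=1,\qquad\rho(\beta)=e_1\cdots e_n .
\]

\begin{lemma}\label{quasi}
For all $g,h\in\Gamma$ we have $\rho(gh)\equiv_{18}\rho(g)\rho(h)$ and $\rho(g)\equiv_{54d(g,h)}\rho(h)$.
\end{lemma}

\begin{proof}
When two words are concatenated to form a reduced word, at most two runs merge into one. In that case $\rho$ is multiplicative up to $\equiv_3$.

In general there are reduced expressions
\[
g=g_1xc,\qquad h=c^{-1}xh_1,\qquad gh=g_1x^{-1}h_1,
\]
where $x$ is empty or equal to $\rr^{\pm1}$. Consequently
\[
\rho(g)\equiv_6\rho(g_1)\rho(c),\quad\rho(h)\equiv_6\rho(c)^{-1}\rho(h_1),\quad\rho(gh)\equiv_6\rho(g_1)\rho(h_1).
\]
This proves the first claim.

If $t$ is conjugate to $(\rr\sv)^{\pm1}$, the first claim gives $\rho(t)\equiv_{36}1$, and so $\rho(gt)\equiv_{54}\rho(g)$. The second claim follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{winding}]
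Put $m=54R+36$, so that $n>4m$. For $g\in Z_R$, Lemma \ref{quasi} gives
\[
\rho(g)\rho(\beta)\equiv_m\rho(\beta)\rho(g).
\]
After fewer than $n$ generators are killed, $\rho(\beta)$ becomes a nonempty product of distinct generators. Such a product has infinite order and generates its own centralizer. Hence
\[
\rho(g)\equiv_m\rho(\beta)^{w(g)}
\]
for some integer $w(g)$. For the same reason, $\rho(\beta)^i\equiv_{4m}\rho(\beta)^j$ implies $i=j$.

So $w(g)$ is unique, and (i) holds. In the situation of (ii), we get $\rho(\beta)^{w(gh)}\equiv_{3m+18}\rho(\beta)^{w(g)+w(h)}$. In the situation of (iii), we get $\rho(\beta)^{w(g)}\equiv_{2m+54R}\rho(\beta)^{w(h)}$. Both subscripts are at most $4m$.
\end{proof}

\section{Proof of Proposition \ref{operators}}\label{sec-op}

\subsection{Hamiltonians on the symmetric product}

Suppose $d_H(\phi_n,\psi^k)<\delta$. Let $F$ generate $\psi$, and put $G_t=kF_{kt}$. Choose $H$ generating $\phi_n$ with $\|H-G\|<\delta$. Normalize $H_t$ and $G_t$ to have mean zero.

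The function $\Sym H_t=\sum_{i=1}^4H_t(p_i)$ generates the induced flow on $W\setminus\Delta$. Choose $V$ with closure disjoint from the trace of $\overline\U$ under this flow. Let $\chi\colon W\to[0,1]$ vanish near $\overline V$ and equal $1$ near that trace. Put $\widehat G=\chi\Sym G$.

The time-one map of $\chi\Sym H$ is the identity on $\U$. Let $f$ be a very small perfect Morse function on $L$, extended in the usual way to a Weinstein neighbourhood inside $\U$. Perturb $\chi\Sym H$ so that its time-one map is composed with $\phi_f^1$, and call the result $\widehat H$. We then have the following properties.

\begin{itemize}
\item[(a)] $\widehat G_{t+1/k}=\widehat G_t$, and $\int_0^1\max_W|\widehat H_t-\widehat G_t|\,dt<4\delta$.
\item[(b)] Each of $f$ and $\widehat H$ has $16$ chords from $L$ to $L$, one for each critical point of $f|_L$. The chords of $f$ are constant, and those of $\widehat H$ all have class $\beta$.
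\item[(c)] The differentials of $CF(L;f)$ and of $C:=CF(L;\widehat H)$ vanish, by Lemma \ref{annulus}.
\item[(d)] We have $|\widetilde{\mathcal A}|\le2q+1$ on the chords of $f$. On the chords of $\widehat H$, the values of $\widetilde{\mathcal A}$ differ by at most $2q+1$.
\end{itemize}

For (d), note that the chords of $\widehat H$ come from a single connected Morse--Bott family of dimension $4$. With cappings transported within this family, their actions are nearly equal and their indices differ by at most $4$.

\subsection{Slit cylinders}

The following domains combine the two half-cylinders used by Albers \cite{Alb}. For an integer $j\ge0$, a \emph{slit cylinder of type $j$} is $\R\times\R/\Z$, with coordinates $(s,t)$, cut open along two rays
\[
(-\infty,s_0]\times\{0\}\quad\text{and}\quad[s_1,\infty)\times\{j/k\},\qquad s_0<s_1 .
\]
We also allow one further cut, along a horizontal segment disjoint from the rays. The boundary circle created by this \emph{finite slit} then carries one extra input, labelled by $f$. Near the tips of the slits we use square roots as coordinates. Since all slits are horizontal, every form $K_{s,t}\,dt$ satisfies the boundary condition.

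We call a form $K$ on a slit cylinder \emph{admissible} if $\|K\|<16\delta+1$ and it has the following behaviour on the ends. It equals $\widehat H_t\,dt$ on the left end, which is an input. It equals $\widehat H_{t-j/k}\,dt$ on the right end, which is the output. On the extra end, if there is one, it is the form given by $f$.

The curvature of $K_{s,t}\,dt$ is $\partial_sK_{s,t}\,ds\wedge dt$. Three modifications of such a form add arbitrarily little to $\|K\|$, and we call them \emph{negligible}:
\begin{itemize}
\item cutting it off within a small distance $\epsilon$ of a point, which costs $O(\epsilon)$;
\item switching on the form given by $f$ in a strip inside the region where it was cut off, which costs $\max|f|$;
\item perturbing it to achieve transversality.
\end{itemize}

\begin{lemma}\label{bound}
There is a universal constant $C_0\ge1$ such that, for every admissible form, every solution of index at most $1$ satisfies $u\cdot\Delta\le C_0(\delta+1)$.
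\end{lemma}

\begin{proof}
There are only two topological types of domain. Each has one input and one output labelled by $\widehat H$, and at most one input labelled by $f$. So (\ref{index}) and (d) bound $E^{\rm top}(u)$ by a universal constant. Now apply (\ref{energy}).
\end{proof}

From now on $R=C_0(\delta+1)$, and $w\colon Z_R\to\Z$ is the given function.

\subsection{The winding number of a solution}

Let $u$ be a solution on a slit cylinder of type $j$ with $u\cdot\Delta\le R$. Compactify the ends by adding the limiting chords. If there is a finite slit, its boundary circle maps to the contractible set $\U$, and we fill it with a disc mapping to $\U$. The result is a map from a compact annulus to $W$. Both boundary loops, based at the tips of the rays and oriented by increasing $t$, have class $\beta$.

Let $c$ be an embedded arc in this annulus that joins the left tip to the right tip and avoids $u^{-1}(\Delta)$. We require its lift to the universal cover to go from height $0$ to height $j/k$. Let $g(u,c)\in\Gamma$ be the class of the path $u\circ c$.

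\begin{lemma}\label{wu}
We have $g(u,c)\in Z_R$, and the integer $w(u):=w(g(u,c))$ does not depend on $c$. It is locally constant in families of solutions, and it is unchanged by gluing a Floer strip to an end. If the same map is regarded as having type $j+k$, then $w(u)$ increases by $1$.
\end{lemma}

\begin{proof}
Consider a point where $u$ meets $\Delta$ with multiplicity $\nu$. A generic local holomorphic perturbation splits it into $\nu$ transverse intersections with the smooth part of $\Delta$. So a small loop around the point gives a product of $\nu$ conjugates of half twists; compare \cite[\S4]{PS26}.

Cutting the annulus along $c$ gives a disc whose boundary has class $g\beta g^{-1}\beta^{-1}$, where $g=g(u,c)$. Hence $d(g\beta,\beta g)\le u\cdot\Delta\le R$.

Any two allowed arcs are isotopic through embedded arcs that cross one point of $u^{-1}(\Delta)$ at a time. Each crossing moves $g$ by a distance of at most $R$. By the previous paragraph, $g$ stays in $Z_R$ throughout. So $w(g)$ is unchanged, by (iii).

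An arc that avoids $u^{-1}(\Delta)$ continues to avoid it, and keeps its class, when $u$ is slightly deformed or when a strip is glued far out on an end. This proves the second sentence of the lemma.

Finally, an arc of type $j+k$ is obtained from $c$ by one twist in a thin collar of the left boundary. This replaces $g$ by $\beta g$, and $w(\beta g)=1+w(g)$ by (i) and (ii).
\end{proof}

\subsection{The operators}

Consider the slit cylinder of type $j$ with $s_0=-1$, $s_1=1$ and no finite slit. Let $K_{s,t}$ interpolate linearly, by monotone cutoffs in $s$, from $\widehat H_t$ at $s=-1$ to $\widehat G_t$ at $s=0$, and then to $\widehat H_{t-j/k}$ at $s=1$. By (a), this form has curvature norm less than $8\delta$. Choose generic perturbations that depend only on $j$ modulo $k$.

Define an endomorphism of $C\otimes\F_2[z^{\pm1}]$ by
\[
S_j(x)=\sum_y\sum_uz^{w(u)}\,y ,
\]
where $u$ runs over the finitely many rigid solutions with input $x$ and output $y$. By Lemma \ref{wu},
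\begin{equation}\label{period}
S_k=zS_0 .
\end{equation}

For $b\in CF(L;f)$, let $P_b\colon C\to C$ be multiplication by $b$. It is defined by a strip carrying a negligible modification of $\widehat H_t\,dt$, with one extra boundary input. By (c), $P_1$ is the identity. Using Lemma \ref{annulus}, fix $a\in CF(L;f)$ with $A(a)=1$.

The next identity is related to Abouzaid's generation criterion \cite{Abo}: a boundary circle that carries the input $a$ can be erased. The point is that this can be done without disturbing the winding numbers.

\begin{lemma}\label{mult}
For all $i,j\ge0$ we have $S_i\,P_a\,S_j=S_{i+j}$.
\end{lemma}

\begin{proof}
We compare two admissible forms on slit cylinders of type $i+j$ with a finite slit. In both cases we insert $a$ at the extra input and count rigid solutions with the weight $z^{w(u)}$. Lemma \ref{bound} ensures that $w(u)$ is defined for all solutions that occur.

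\emph{First domain.} Glue the domains of $S_j$, $P_a$ and $S_i$ with long necks, translating the last two by $j/k$ in the $t$ direction. The result has a long finite slit at height $j/k$. Since $\widehat G_{t-j/k}=\widehat G_t$, its form is a negligible modification of the interpolation
\[
\widehat H_t\ \to\ \widehat G_t\ \to\ \widehat H_{t-j/k}\ \to\ \widehat G_t\ \to\ \widehat H_{t-(i+j)/k},
\]
which has curvature norm less than $16\delta$.

A rigid solution $u$ is glued from rigid solutions $u_1,v,u_2$ on the three pieces. Take the arc that follows an arc for $u_1$, then runs along the finite slit, and then follows an arc for $u_2$. The middle part maps to $L$. So the class of this arc is the product of the classes of the other two, and (ii) gives $w(u)=w(u_1)+w(u_2)$. The weighted count is therefore $S_iP_aS_j$.

\emph{Second domain.} Realize the annulus that defines $A$ as a half-plane with a horizontal slit. Put the input on the slit and the output at infinity, and use a form supported on the two ends, up to a small perturbation. Glue its output to the extra input of the strip that defines multiplication. Then glue this strip to the output of the domain of $S_{i+j}$.

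The result has a very short finite slit close to the right ray. Its form is a negligible modification of the form that defines $S_{i+j}$. The arc can be chosen inside the piece coming from $S_{i+j}$, so this piece alone determines $w(u)$. The weighted count is therefore $P_{A(a)}S_{i+j}=S_{i+j}$.

\emph{Comparison.} We join the second domain and form to the first as follows. Switch off the $f$-term on the neck around the short slit. Move the finite slit and the tips of the rays to their positions in the first domain, keeping all slits horizontal and carrying along the modification at the extra input. Interpolate linearly between the two functions $K_{s,t}$.

Moving horizontal slits does not change the curvature of $K_{s,t}\,dt$, and the norm of this curvature is a convex function of $K_{s,t}$. So all forms along the path are admissible.

For a generic such path, consider the one-dimensional parametrized moduli space. By Lemma \ref{wu}, $w$ is locally constant on its compactification. The boundary consists of the solutions counted above, together with configurations in which a Floer strip of index one breaks off at an end.

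In a broken configuration, $w$ depends only on the main component. For a fixed main component and fixed external chords, the number of possible strips is a matrix entry of a Floer differential, so it is even by (c). Thus the broken configurations cancel separately for each value of $w$, and the two weighted counts agree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{operators}]
Put $E_j=P_aS_j$. Lemma \ref{mult} gives $E_iE_j=E_{i+j}$, and (\ref{period}) gives $E_k=zE_0$.

At $z=1$, the map $S_0$ is the ordinary operation defined by an annulus. Under the continuation isomorphism $C\cong HF(L)$, the map $E_0|_{z=1}$ is therefore $b\mapsto a\cdot A(b)$. By Lemma \ref{annulus}, its image is spanned by $a\ne0$, so it has rank one.
\end{proof}

This completes the proof of Theorem \ref{sphere}, and with it the proof of Theorem \ref{main}.

\begin{thebibliography}{CHMSS22}

\bibitem[Abo10]{Abo} M. Abouzaid, \emph{A geometric criterion for generating the Fukaya category}, Publ. Math. IH\'ES 112 (2010).

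\bibitem[Alb08]{Alb} P. Albers, \emph{A Lagrangian Piunikhin--Salamon--Schwarz morphism and two comparison homomorphisms in Floer homology}, Int. Math. Res. Not. (2008).

\bibitem[AFO17]{AFO} P. Albers, U. Frauenfelder and A. Oancea, \emph{Local systems on the free loop space and finiteness of the Hofer--Zehnder capacity}, Math. Ann. 367 (2017).

\bibitem[BX26]{BX} S. Bai and G. Xu, \emph{Integral Hamiltonian Floer theory: foundations}, arXiv:2606.15847.

\bibitem[BC09]{BC} P. Biran and O. Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. 13 (2009).

\bibitem[Cho20]{Cho} A. Chor, \emph{Eggbeater dynamics on symplectic surfaces of genus 2 and 3}, arXiv:2012.08930.

\bibitem[CHMSS22]{CHMSS} D. Cristofaro-Gardiner, V. Humili\`ere, C. Y. Mak, S. Seyfaddini and I. Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi 10 (2022).

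\bibitem[FO99]{FO} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999).

\bibitem[Gru26]{Gru} N. Grunder, \emph{Braid stability and a Floer theory of braid isotopies}, arXiv:2609.34961.

\bibitem[HS95]{HS} H. Hofer and D. Salamon, \emph{Floer homology and Novikov rings}, in The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[Kha22]{Kha} M. Khanevsky, \emph{Hofer's distance between eggbeaters and autonomous Hamiltonian diffeomorphisms on surfaces}, arXiv:2205.15806.

\bibitem[MS17]{MS17} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford University Press, 2017.

\bibitem[OP14]{OP} K. Ono and A. Pajitnov, \emph{On the fixed points of a Hamiltonian diffeomorphism in presence of fundamental group}, arXiv:1405.2505.

\bibitem[Par16]{Par} J. Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016).

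\bibitem[PS16]{PS16} L. Polterovich and E. Shelukhin, \emph{Autonomous Hamiltonian flows, Hofer's geometry and persistence modules}, Selecta Math. 22 (2016).

\bibitem[PS26]{PS26} L. Polterovich and E. Shelukhin, \emph{The space of equators has infinite Hofer's diameter}, arXiv:2610.31940.

\bibitem[PSS17]{PSS17} L. Polterovich, E. Shelukhin and V. Stojisavljevi\'c, \emph{Persistence modules with operators in Morse and Floer theory}, Mosc. Math. J. 17 (2017).

\bibitem[Rol09]{Rol} P. Rolli, \emph{Quasi-morphisms on free groups}, arXiv:0911.4234.

\bibitem[Sei08]{Sei} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[She16]{She} N. Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).

\bibitem[Ush13]{Ush13} M. Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

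\bibitem[UZ16]{UZ} M. Usher and J. Zhang, \emph{Persistent homology and Floer--Novikov theory}, Geom. Topol. 20 (2016).

\bibitem[Wan25]{Wan} Z. W. Wang, \emph{Complexity of Hofer's geometry in higher dimensional manifolds}, arXiv:2512.10503.

\bibitem[Zha19]{Zha19} J. Zhang, \emph{$p$-cyclic persistent homology and Hofer distance}, J. Symplectic Geom. 17 (2019); arXiv:1605.07594.

\end{thebibliography}

\end{document}
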